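\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\phg}{\mathrm{phg}}
\newcommand{\Dmax}{D_{\max}}
\newcommand{\Dmin}{D_{\min}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Classical and quantum completeness]{Classical and quantum completeness for real principal type operators: equivalence in low dimensions and counterexamples in dimension three}
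\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colin de Verdi\`ere and Le Bihan conjectured that a symmetric second order operator on a closed manifold is essentially self-adjoint exactly when the Hamilton flow of its symbol is complete. We prove this on closed surfaces for all second order pseudodifferential operators without radial points, and in particular for all Lorentzian metrics. We then show that both implications fail for wave operators in every dimension $n\geq 3$. On the circle, we extend Taira's equivalence theorem to perturbations of any lower order and compute the deficiency indices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and history}

Let $P$ be a symmetric pseudodifferential operator on a closed manifold $M$ with a smooth density. One calls $P$ \emph{classically complete} if the Hamilton vector field of its symbol is complete, and \emph{quantum complete} if $P$ is essentially self-adjoint on $C^\infty(M)$. Colin de Verdi\`ere and Le Bihan \cite{CB} conjectured that these properties are equivalent for second order differential operators, the symbol being the sum of the principal and subprincipal symbols. For a closed pseudo-Riemannian manifold, the conjecture says that $\Box_g$ is essentially self-adjoint if and only if $g$ is geodesically complete; see the recent discussion in \cite[\S1]{MO}. Extensions to pseudodifferential operators of principal type are also asked for in \cite{CB}.

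The closest earlier results are the following.
\begin{itemize}
\item Taira \cite[Theorem 1.1]{Ta} proved the equivalence on the circle for real principal type operators of any order $m\ge0$, with polyhomogeneous perturbations of order $m-\kappa$, $\kappa>\frac12$. He left open the range $0<\kappa\leq\frac12$ and the case of higher dimensions.
\item In \cite{CB}, the conjecture is proved on the circle when the leading coefficient has zeros of finite order. It is also proved for Lorentzian $2$-tori which are smoothly conformal to a flat torus, or which have a closed null leaf whose return map is not tangent to the identity to infinite order.
\item Essential self-adjointness is known for large classes of locally symmetric spaces \cite{KK,MO}, in agreement with the conjecture.
\item Without compactness the two notions differ. Rauch and Reed \cite{RR} gave examples among one-dimensional Schr\"odinger operators, and Kami\'nski \cite{K} gave a complete Lorentzian metric on $\R^4$ which is quantum incomplete.
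\end{itemize}

Here we remove the restriction on $\kappa$, prove an equivalence theorem on surfaces, and show that there is no such theorem in dimension three or more.

\subsection{Results on classical and quantum completeness}

The principal symbol $p$ of $P\in\Psi^m_{\phg}$ is taken to be smooth on $T^*M$ and homogeneous for $|\xi|\geq1$. Let $\Sigma\subset T^*M\setminus0$ be the characteristic set. Conditions on $\Sigma$ refer to the homogeneous extension of $p$. As in \cite{Ta}, $p$ is of \emph{real principal type} if it is real and $dp\neq0$ on $\Sigma$. A point of $\Sigma$ is \emph{radial} if $H_p\in\R\,\xi\cdot\pa_\xi$ there.

On $\T=\R/2\pi\Z$, the characteristic set of a real principal type symbol is a finite union of half-lines.

\begin{thm}\label{thmcircle}
Let $m\geq0$ and let $P\in\Psi^m_{\phg}(\T)$ be symmetric and of real principal type. Let $N$ be the number of half-lines in $\Sigma$. Let $\kappa>0$ and let $V\in\Psi^{m-\kappa}$ be symmetric. Then the deficiency indices of $(P+V)|_{C^\infty(\T)}$ are $(0,0)$ if $m\leq1$ and $(N/2,N/2)$ if $m>1$. In particular, $P+V$ is essentially self-adjoint if and only if $H_p$ is complete.
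\end{thm}

Next let $M$ be a closed surface and suppose that there are no radial points. Then $\Sigma/\R_+$ is a regular level set in the orientable manifold $S^*M$, and $H_p$ induces a nonsingular oriented foliation on it. Hence $\Sigma/\R_+$ is a finite, possibly empty, union of foliated tori.

\begin{thm}\label{thmsurf}
Let $M$ be a closed surface and let $P\in\Psi^2_{\phg}(M)$ be symmetric, with no radial points. Let $q$ be any real polyhomogeneous symbol of order two with the same principal part as $P$. Then the following are equivalent.

\noindent$(i)$ $H_q$ is complete on $T^*M$.

\noindent$(i')$ The trajectories of $H_q$ contained in $\{q=0\}$ are complete.

\noindent$(ii)$ $P$ is essentially self-adjoint on $C^\infty(M)$.

\noindent$(iii)$ On each component of $\Sigma/\R_+$, either every leaf is closed or no leaf is closed.

\noindent If these conditions fail, then both deficiency indices are infinite.
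\end{thm}

One can take $q=p$ as in \cite{Ta}, or include the subprincipal symbol as in \cite{CB}. No arithmetic condition on rotation numbers is needed, and return maps may be tangent to the identity to infinite order.

\begin{cor}\label{corsurf}
Let $M$ be a closed surface.

\noindent$(i)$ For a Lorentzian metric $g$ on $M$, geodesic completeness, null geodesic completeness and essential self-adjointness of $\Box_g$ are equivalent.

\noindent$(ii)$ If $P\in\Psi^2_{\phg}(M)$ is symmetric and of real principal type, and $H_p$ is complete, then $P$ is essentially self-adjoint.
\end{cor}

\begin{proof}
A nondegenerate quadratic form has no radial points, which gives $(i)$. On a ray of radial points where $dp\neq0$, the Hamilton equation is $\frac{d}{dt}|\xi|=c|\xi|^2$ with $c\neq0$. So the operator in $(ii)$ has no radial points.
\end{proof}

\begin{rem}
For Lorentzian tori, the characterization of null completeness by the null foliations is due to Carri\`ere--Rozoy \cite{CR} and Mounoud \cite{Mo}. Romero and S\'anchez conjectured that a null complete closed Lorentzian manifold is complete (see \cite[\S1]{Me}). Corollary \ref{corsurf} proves this for surfaces. For dimension three, see Remark \ref{remnull}.
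\end{rem}

The hypotheses of Theorem \ref{thmsurf} are needed in the following sense.

\begin{prop}\label{propsharp}
$(i)$ There is a symmetric $P\in\Psi^2_{\phg}(\T^2)$ of real principal type, with radial points, which is essentially self-adjoint although $H_p$ is incomplete.

\noindent$(ii)$ Let $1<r<m$. There are symmetric $P\in\Psi^m_{\phg}(\T^2)$ and $V\in\Psi^r_{\phg}(\T^2)$ such that $p$ has no radial points and $H_p$ is complete, but $P+V$ is not essentially self-adjoint.
\end{prop}

Taking $r=m-1$ in $(ii)$ shows that Theorem \ref{thmsurf} fails for every order $m>2$. Taking $m=2$ shows that, unlike on the circle, perturbations of order $r\in(1,2)$ cannot be allowed.

Theorem \ref{thmcircle} is proved in Section \ref{seccircle}. The classical part of Theorem \ref{thmsurf} is proved in Section \ref{secclassical}. Its quantum part and Proposition \ref{propsharp} are proved in Section \ref{secquantum}.

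\subsection{Results in higher dimensions}

Both implications in the conjecture of \cite{CB} are false, even for wave operators.

\begin{thm}\label{thmcounter}
Let $n\geq3$.

\noindent$(i)$ There is a smooth closed Lorentzian $n$-manifold $(M,g)$ with an incomplete null geodesic such that $\Box_g$ is essentially self-adjoint on $C^\infty(M)$. For $n\geq4$, it can be chosen real analytic and locally homogeneous.

\noindent$(ii)$ There is a smooth, geodesically complete, closed Lorentzian $n$-manifold $(M,g)$ such that $\Box_g$ is not essentially self-adjoint on $C^\infty(M)$.
\end{thm}

The proof, given in Section \ref{seccounter}, yields smooth examples of both kinds in every indefinite signature with $n\geq3$. Thus the conjecture holds for all closed pseudo-Riemannian manifolds of a given signature if and only if the signature is definite or $n\le2$.

\subsection{Idea of the proofs}

The proof in \cite{Ta} constructs eigenfunctions with non-real eigenvalues. We study instead the boundary form $\Im(u,Pu)$ on the maximal domain. This form can be localized near each component of $\Sigma$, so a microlocal normal form suffices and no resolvent is needed.

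On a surface, the normal form reduces the problem to a vector field on a torus. If a leaf spirals onto a closed leaf, a wave transported along a tube around it has a nonzero boundary form. Otherwise, Denjoy's inequality gives a sequence of length scales $\ell_n\to0$ which are almost invariant under the holonomy. We use $\ell_n$ to control the classical momentum, and also as the variable width of a Friedrichs mollifier.

The counterexamples are hyperbolic torus bundles, on which $\Box_g$ splits into Schr\"odinger operators on $\R$. The mechanisms, reflection and transmission, are those of \cite{RR}. The new difficulty comes from compactness: in dimension three our potentials must satisfy $W(t+1)=\lambda^2W(t)$, so one smooth profile has to work at all frequencies. For Theorem \ref{thmcounter} $(ii)$, we insert into the profile one oscillating piece for each period, which cancels the reflection in that period. The pieces interact, and we choose them all at once by a fixed point argument.

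\subsection{Possible generalizations}

Our results do not cover orders $1<m<2$ on surfaces, and the operator in Proposition \ref{propsharp} $(i)$ is not differential. The metric in Theorem \ref{thmcounter} $(ii)$ is not analytic. We do not know whether completeness implies essential self-adjointness for real analytic metrics.

\subsection{Notation}

We write $\Psi^m$ for the operators with symbols in $S^m=S^m_{1,0}$, $\Psi^m_{\phg}$ for the polyhomogeneous ones, and $\WF'(A)$ for the microsupport of $A$. We use the calculus of pseudodifferential and Fourier integral operators in \cite[Chapters 18 and 25]{Ho}. The $L^2$ norm is $\|\cdot\|$. The inner product $(\cdot,\cdot)$ is linear in the second variable, and also denotes the pairing of $H^{-s}$ with $H^s$. For a vector field $X$, we put $D_X=-iX$.

\section{Criteria for essential self-adjointness}\label{seccrit}

In this section, $P\in\Psi^m(M)$ is symmetric and elliptic outside a closed cone $\Sigma$. We give $\Dmax=\{u\in L^2\mid Pu\in L^2\}$ the graph norm, and denote by $\Dmin$ the closure of $C^\infty(M)$ in it. The \emph{boundary form} is the Hermitian form
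\[
\bb(u)=\Im(u,Pu),\qquad u\in\Dmax .
\]
By von Neumann's theory \cite[\S X.1]{RS}, we can write $u=u_0+u_++u_-$ with $u_0\in\Dmin$ and $Pu_\pm=\pm iu_\pm$, and then $\bb(u)=\|u_+\|^2-\|u_-\|^2$. So the deficiency indices are the maximal dimensions of subspaces on which $\bb$ is positive, respectively negative, definite. Essential self-adjointness is equivalent to $\bb=0$, and also to $\Dmax=\Dmin$.

We recall Friedrichs' lemma.

\begin{lem}[{\cite[Lemma E.45]{DZ}}]\label{lemFr}
Let $A\in\Psi^k$, $u\in H^s$ and $Au\in H^{s-k+1}$. There are $u_n\in C^\infty$ with $u_n\to u$ in $H^s$ and $Au_n\to Au$ in $H^{s-k+1}$.
\end{lem}

\begin{cor}\label{corFr}
If $m\leq1$, then $P$ is essentially self-adjoint. If $m>1$ and a sequence $u_n\in H^{m-1}$ is bounded in $\Dmax$ and converges to $u$ in $L^2$, then $u\in\Dmin$.
\end{cor}

\begin{proof}
The first claim is Lemma \ref{lemFr} with $(k,s)=(1,0)$. With $(k,s)=(m,m-1)$ it gives $u_n\in\Dmin$, and $\Dmin$ is weakly closed in $\Dmax$.
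\end{proof}

\begin{lem}\label{lemloc}
Let $m>1$. Suppose that $\Pi_1,\dots,\Pi_N\in\Psi^0$ have disjoint microsupports and that $\sum\Pi_j=I$ microlocally near $\Sigma$. For $u\in\Dmax$, we have
\[
\Pi_ju\in\Dmax,\qquad u-\sum_j\Pi_ju\in H^m\subset\Dmin,\qquad \bb(u)=\sum_j\bb(\Pi_ju).
\]
\end{lem}

\begin{proof}
By elliptic regularity, $u$ is microlocally in $H^m$ away from $\Sigma$. The microsupports of $[P,\Pi_j]$ and $I-\sum\Pi_j$ do not meet $\Sigma$, which gives the first two claims. For $j\neq k$, the wavefront sets of $\Pi_ju$ and $\Pi_ku$ are disjoint. Hence $(\Pi_ju,P\Pi_ku)=(P\Pi_ju,\Pi_ku)$, and the cross terms in $\bb$ cancel.
\end{proof}

\section{Operators on the circle}\label{seccircle}

Put $H=P+V$. We may assume $\kappa\leq1$ and, by Corollary \ref{corFr}, $m>1$. Write $p=a_\pm(x)|\xi|^m$ for $\pm\xi\geq1$. After a translation and possibly the reflection $x\mapsto-x$, a given half-line of $\Sigma$ becomes $\Sigma_0=\{0\}\times\R_+$. Let $s$ be the sign of $\pa_xp$ on $\Sigma_0$. We regard objects localized near $x=0$ as defined on $\R$.

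\subsection{A normal form}

For earlier normal forms at radial points, see \cite{GS}.

\begin{lem}\label{lemnf1}
There are a conic neighborhood $U$ of $\Sigma_0$, an operator $Q\in\Psi^{m/2}$ which is elliptic on $U$ and has compactly supported kernel, and a real symbol $\gamma(\xi)\in S^{-\kappa}$ such that
\[
H=s\,Q^*(x-\gamma(D_x))Q\quad\text{microlocally on }U.
\]
\end{lem}

\begin{proof}
We work on $U=(-\delta,\delta)\times\R_+$ with $\delta$ small. There $q_0=(sp/x)^{1/2}$ is an elliptic symbol of order $m/2$. Start with $Q_0=\Op(q_0)$ and $\gamma_0=0$. Suppose that $Q_j-Q_0\in\Psi^{m/2-\kappa}$, that $\gamma_j\in S^{-\kappa}$ is real, and that
\[
R_j=sH-Q_j^*(x-\gamma_j(D_x))Q_j
\]
has order $m-(j+1)\kappa$ on $U$. This is true for $j=0$. As $R_j$ is symmetric, it has a real symbol $r$ modulo one order lower. By Taylor's formula at $x=0$,
\[
r/q_0^2=-\beta(\xi)+2x\,e(x,\xi)
\]
with real $\beta,e$ of order $-(j+1)\kappa$. Set $\gamma_{j+1}=\gamma_j+\beta$ and $Q_{j+1}=Q_j+\Op(eq_0)$. Since $\kappa\leq1$, the symbol of $R_j-R_{j+1}$ equals $q_0^2(2xe-\beta)=r$ modulo order $m-(j+2)\kappa$. This completes the induction step, and asymptotic summation gives $Q$ and $\gamma$.
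\end{proof}

\subsection{Proof of Theorem \ref{thmcircle}}

Let $u\in L^2$ be supported near $0$, with $\WF(u)\subset U$. Put $v=Qu\in H^{-m/2}$ and $g=(x-\gamma(D_x))v$. By ellipticity of $Q^*$, we have $Hu\in L^2$ if and only if $g\in H^{m/2}$. Assume that this holds.

Let $\Gamma$ be a real primitive of $\gamma$ and put $f=e^{i\Gamma}\hat v$, where the Fourier transform is unitary. Then $if'=e^{i\Gamma}\hat g$, which is integrable because $m>1$. So the limit $c(u)=f(+\infty)$ exists, while $f(-\infty)=0$ because $\WF(v)\subset\{\xi>0\}$. The error in Lemma \ref{lemnf1} is symmetric and smoothing on $\WF(u)$, so it does not contribute to $\bb(u)$. Therefore
\begin{equation}\label{flux1}
\bb(u)=s\Im(v,g)=s\Re\int_\R\bar ff'\,d\xi=\frac s2|c(u)|^2 .
\end{equation}

The functional $c$ is not zero. Take a smooth $\psi$ equal to $0$ for $\xi\leq0$ and to $1$ for $\xi\geq1$, and let $\hat v_0=\psi e^{-i\Gamma}$. Then $v_0\in H^{-m/2}$ and $(x-\gamma(D_x))v_0\in\mathcal S$. Since $\pa_\xi^k\hat v_0=O(\langle\xi\rangle^{-\kappa k})$, we have $\WF(v_0)\subset\Sigma_0$, and $v_0$ agrees with a Schwartz function outside any neighborhood of $0$. Applying a microlocal parametrix of $Q$ gives $u\in L^2$, supported near $0$, with $\WF(u)\subset\Sigma_0$ and $Qu-v_0\in\mathcal S$. Then $u\in\Dmax$ and $c(u)=1$.

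Now apply Lemma \ref{lemloc} with one cutoff for each half-line. By \eqref{flux1}, $\bb=\frac12\sum_{j=1}^Ns_j|c_j|^2$ with $(c_1,\dots,c_N):\Dmax\to\mathbb C^N$ surjective. The signs $s_j$ are those of $\pm a_\pm'$ at the zeros of $a_\pm$. For each of the two functions these signs alternate around the circle, so the deficiency indices are $(N/2,N/2)$. Finally, $H_p$ is complete if and only if $m\leq1$ or $N=0$, by \cite[Theorem 1.1, $(i)\Leftrightarrow(iii)$]{Ta}. \qed

\section{The structure of the symbol on a surface}\label{secclassical}

We now work under the assumptions of Theorem \ref{thmsurf}. Fix a component $T$ of $\Sigma/\R_+$, and let $\Sigma_T$ be the cone over it. We call $T$ \emph{regular} if all or none of its leaves are closed.

\subsection{The characteristic foliation}

\begin{lem}\label{lemchi}
Remove the zero section from the conormal bundle of the foliation of $T$. For one of the two resulting components $\cN\subset T^*T\setminus0$, there is a homogeneous canonical transformation $\chi$ from a conic neighborhood of $\cN$ onto a conic neighborhood of $\Sigma_T$, with $\chi(\cN)=\Sigma_T$.
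\end{lem}

\begin{proof}
Let $\beta$ be the restriction to $T$ of a contact form of $S^*M$. It annihilates the leaves by Euler's identity, and it has no zeros because there are no radial points. The graph of $\beta$ defines a surface in $S^*T$, on which the tautological form also restricts to $\beta$.

We use Giroux's theorem \cite[Theorem 2.5.22]{Ge}: if two closed oriented surfaces in cooriented contact $3$-manifolds have diffeomorphic oriented characteristic foliations, then a contactomorphism between neighborhoods maps one surface onto the other. After composing with the antipodal map of $S^*T$ if necessary, this contactomorphism preserves the coorientation. Its homogeneous lift is $\chi$.
\end{proof}

\begin{lem}\label{lemfol}
$(i)$ If $T$ is regular, it has coordinates $(x,y)\in(\R/\Z)^2$ in which the foliation is spanned by
\begin{equation}\label{X}
X=\pa_x+c(x,y)\pa_y .
\end{equation}
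Moreover, there are integers $0<k_1<k_2<\cdots$ such that the return map $f$ of $\{x=0\}$ satisfies $C^{-1}\leq(f^{k_n})'\leq C$ for all $n$.

\noindent$(ii)$ Suppose that $T$ is not regular, and choose either orientation of the leaves. Then $T$ contains an annulus with coordinates $(x,y)\in\R/\Z\times(-1,1)$ in which the leaves are directed by a vector field \eqref{X}, and there is an open interval $I$ with the following property. The solutions $\phi_x(y_0)$ of $dy/dx=c$, $y(0)=y_0\in I$, stay in a fixed compact part of the annulus for $x\geq0$, and
\[
\Phi:[0,\infty)\times I\to T,\qquad\Phi(x,y_0)=(x\bmod1,\phi_x(y_0))
\]
is injective.
\end{lem}

\begin{proof}
$(i)$ If all leaves are closed, their holonomy is trivial, since a non-fixed point of an increasing local return map gives a non-closed leaf. The foliation is then a trivial circle bundle, and we can take $c=0$.

If no leaf is closed, the foliation is the suspension of an orientation preserving circle diffeomorphism $f$ with irrational rotation number \cite[\S14.2]{KH}. As $f$ is isotopic to the identity, we get the coordinates. Denjoy's inequality \cite[Chapter VI]{He} states that $|\log(f^k)'|\leq\operatorname{Var}(\log f')$ whenever $k$ is the denominator of a convergent of the rotation number.

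$(ii)$ Cutting $T$ along a closed leaf gives an annulus. By the Poincar\'e--Bendixson theorem, a non-closed leaf spirals onto a closed leaf in the chosen direction. Take a tubular neighborhood of this closed leaf. Let $I$ lie strictly between two consecutive intersections of the spiral with $\{x=0\}$, close to the closed leaf. The intervals $\phi_n(I)$, $n\geq0$, are disjoint, so $\Phi$ is injective.
\end{proof}

Let $(\xi,\eta)$ be dual to $(x,y)$. Replacing $y$ by $-y$ if necessary, we assume $\eta>0$ on $\cN$. Put $Y=\pa_y$. In case $(ii)$, we shrink the annulus slightly and extend $(X,Y)$ to a frame of $T$, with $X$ tangent to the leaves and $\zeta(Y)>0$ for $\zeta\in\cN$. In both cases we write $\zeta_X,\zeta_Y$ for the symbols of $D_X,D_Y$. In the coordinates, $\zeta_X=\xi+c\eta$ and $\zeta_Y=\eta$.

\subsection{Construction of the length scales}

\begin{lem}\label{lemscale}
If $T$ is regular, there are smooth functions $\ell=\ell_n>0$ and $h=h_n$ on $T$ such that, with $C$ independent of $n$,
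\begin{equation}\label{scale}
\ell\leq C/n,\qquad X\ell=c_y\ell+h\ell^2,\qquad|\pa_y\ell|+|h|+|Xh|+\ell|\pa_yh|\leq C .
\end{equation}
\end{lem}

\begin{proof}
We average the derivative of the holonomy, as is customary for circle diffeomorphisms \cite{He}. Let $\Theta_\sigma$ be the flow of $X$ and, for $z\in T$, put
\[
w(\sigma,z)=\exp\int_0^\sigma c_y(\Theta_{\sigma'}z)\,d\sigma',\qquad A(z)=\int_0^{k_n}w(\sigma,z)\,d\sigma .
\]
Then $d\Theta_\sigma(\pa_y)=w\,\pa_y$. By Lemma \ref{lemfol} $(i)$, $w$ is bounded above and below by positive constants for $\sigma\in[k_j-1,k_j]$, uniformly in $j$ and $z$. So $A\geq n/C$.

Set $\ell=1/A$ and $h=1-w(k_n,\cdot)$. From
\[
Xw=\big(c_y(\Theta_\sigma z)-c_y(z)\big)w=\pa_\sigma w-c_y(z)w
\]
we get $|h|+|Xh|\leq C$ and $XA=-h-c_yA$. The latter is the equation for $\ell$. For $0\leq\sigma\leq k_n$,
\[
|\pa_y\log w(\sigma,z)|=\Big|\int_0^\sigma c_{yy}(\Theta_{\sigma'}z)\,w(\sigma',z)\,d\sigma'\Big|\leq CA(z).
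\]
Hence $|\pa_yA|\leq CA^2$ and $|\pa_yh|\leq CA$.
\end{proof}

\subsection{Proof of Theorem \ref{thmsurf}, $(i)\Leftrightarrow(i')\Leftrightarrow(iii)$}

The principal part of $q\circ\chi$ vanishes simply on $\cN$. Dividing its two leading terms by $\zeta_X$ with remainder, we get near $\cN$
\[
q\circ\chi=e\,(\zeta_X+b_0)+r,
\]
where $e\in S^1$ is elliptic, $b_0\in C^\infty(T)$ and $r\in S^0$ are real. On a fixed level set of $q$, for $\eta$ large, we have $\zeta_X+b_0=O(\eta^{-1})$. The Hamilton equations there are $\dot x=e+O(\eta^{-1})$, $\dot y=ec+O(\eta^{-1})$ and $\dot\eta=-ec_y\eta+O(\eta)$. With $x$ as a parameter, they become
\begin{equation}\label{ham}
\frac{dy}{dx}=c+O(\eta^{-2}),\qquad\frac{d\eta}{dx}=-c_y\eta+O(1),\qquad\Big|\frac{dx}{dt}\Big|\asymp\eta .
\end{equation}

Assume $(iii)$, and suppose that a trajectory leaves every compact set as $t$ tends to a finite time $t_*$. Since $q$ is conserved, it eventually stays near a single cone $\Sigma_T$, and $\eta\to\infty$. By \eqref{scale} and \eqref{ham}, $\frac d{dx}(\ell_n\eta)=O(\ell_n^2\eta+\ell_n+\eta^{-1})$. Hence
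\[
\Big|\frac d{dt}(\ell_n\eta)\Big|\leq C\big(1+(\ell_n\eta)^2\big)
\]
near $t_*$, uniformly in $n$. Integration gives $\frac\pi2-\arctan(\ell_n\eta)(t)\leq C|t_*-t|$. Letting $n\to\infty$ and then $t\to t_*$, we get a contradiction. This proves $(i)$, and $(i)\Rightarrow(i')$ is trivial.

Now suppose that some $T$ is not regular. Put $w(x,y_0)=\pa\phi_x/\pa y_0$, so that $\pa_x\log w=c_y\circ\Phi$. We use the classical distortion argument of Denjoy and Schwartz. Injectivity of $\Phi$ gives $\int_0^\infty|\phi_x(I)|\,dx<\infty$. So the oscillation of $\log w(x,\cdot)$ on $I$ is bounded, and $w(x,y_0)\asymp|\phi_x(I)|$. It follows that
\begin{equation}\label{dist}
w\leq C,\qquad\int_0^\infty\sup_Iw\,dx<\infty,\qquad|\pa_{y_0}\log w|\leq C\int_0^xw\,dx'\leq C .
\end{equation}
Write $y=\phi_x(y_0)$ and $\nu=w\eta$. As long as $y_0\in I$ and $\nu$ is large, \eqref{ham} and \eqref{dist} give
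\[
\frac{dy_0}{dx}=O(w\nu^{-2}),\qquad\frac{d\nu}{dx}=O(w),\qquad\frac{dt}{dx}=O(w\nu^{-1}).
\]
Start at $x=0$ with $y_0$ the midpoint of $I$, with $\nu$ large, and with $\xi$ chosen so that $q=0$. By \eqref{dist}, $y_0$ stays in $I$ and $\nu$ stays large for all $x\geq0$, and $x$ reaches $+\infty$ in finite time. So $(i')$ fails. \qed

\section{Essential self-adjointness on a surface}\label{secquantum}

\subsection{Reduction to a vector field}

We give $T$ the area form which equals $1$ on $(X,Y)$. Then $D_Y^*D_X$ is symmetric, because
\[
(D_Yv,D_Xu)-(D_Xv,D_Yu)=\int_Tdu\wedge d\bar v=0 .
\]
Let $s$ be the sign of $(p\circ\chi)/\zeta_X$ near $\cN$.

\begin{lem}\label{lemnf2}
There are a Fourier integral operator $G$ of order zero associated with $\chi$ and elliptic on $\cN$, a real $b\in C^\infty(T)$, and $R\in\Psi^0(T)$ such that, microlocally near $\cN$,
\begin{equation}\label{nf2}
G^*PG=sD_Y^*L+R,\qquad L=D_X+b .
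\end{equation}
\end{lem}

\begin{proof}
The Maslov bundle is flat and $H^2(T;\Z)$ has no torsion, so this bundle is trivial as a smooth line bundle near $\cN$. Hence there is a polyhomogeneous $G_0$ of order zero associated with $\chi$ and elliptic on $\cN$. Multiplying it by an elliptic operator of order zero, we can arrange that $G_0^*PG_0$ has principal symbol $s\zeta_X\zeta_Y$ near $\cN$.

There $sG_0^*PG_0-D_Y^*D_X$ is symmetric of order one, so its principal symbol is real. Write this symbol as $b\zeta_Y+2r\zeta_X\zeta_Y$, with $b\in C^\infty(T)$ real and $r$ real and homogeneous of degree $-1$. Then $G=G_0(I-\Op(r))$ satisfies \eqref{nf2}.
\end{proof}

Choose $\Pi\in\Psi^0(T)$ equal to $I$ near $\cN$, microsupported in a small cone on which $G$ and $D_Y$ are elliptic and \eqref{nf2} holds. Put $F=G\Pi$. Let $F'$ be a microlocal inverse of $G$ near $\cN$, cut off to the region where $\Pi=I$. Define
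\[
\cE=\{v\in L^2(T)\mid Lv\in H^1\},\qquad\|v\|_{\cE}=\|v\|+\|Lv\|_{H^1}.
\]
Since $L$ is elliptic on $\WF'([L,\Pi])$,
\begin{equation}\label{comm}
\|[L,\Pi]v\|_{H^1}\leq C(\|Lv\|+\|v\|).
\end{equation}

\begin{lem}\label{lemtransfer}
The map $F:\cE\to\Dmax$ is bounded, $F'$ maps $\Dmax$ into $\cE$, and
\begin{equation}\label{flux2}
\bb(Fv)=s\Im(\Pi v,D_Y^*L\Pi v)+O(\|v\|^2),\qquad v\in\cE .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{nf2} and \eqref{comm}, $\|G^*PFv\|\leq C\|v\|_{\cE}$. Ellipticity of $G^*$ gives the same bound for $PFv$, and \eqref{flux2} follows from \eqref{nf2}.

The operators $FF'$ belonging to the various components $T$ satisfy the assumptions of Lemma \ref{lemloc}. So if $u\in\Dmax$ and $v=F'u$, then $PFv\in L^2$. As $\Pi v-v$ is smooth, \eqref{nf2} gives $D_Y^*Lv\in L^2$. Since $D_Y^*$ is elliptic on $\WF(v)$, we get $Lv\in H^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thmsurf}, $(iii)\Rightarrow(ii)$}

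The commutator of $L$ with an ordinary mollifier is in general only uniformly bounded on $L^2$. With the widths $\ell_n$ we gain one derivative.

\begin{prop}\label{propmoll}
Let $T$ be regular and $v\in\cE$. There is a sequence $v_n\in H^1$ which is bounded in $\cE$ and converges to $v$ in $L^2$.
\end{prop}

\begin{proof}
Take $\ell=\ell_n$ and $h=h_n$ from Lemma \ref{lemscale}. All constants below are independent of $n$. Note that $|\nabla\ell|\leq C$. For $z=(x,y)$ put $z_t=(x,y+t\ell(z))$. There is $\delta>0$ such that the maps $z\mapsto z_t$, $|t|\leq\delta$, are uniformly bi-Lipschitz. For $a\in C_c^\infty(T\times(-\delta,\delta))$ define
\[
K[a]v(z)=\int a(z,t)v(z_t)\,dt,\qquad\text{so that}\quad\|K[a]v\|\leq C\sup|a|\,\|v\| .
\]
By \eqref{scale} and Taylor's formula, $c(z)+tX\ell(z)-c(z_t)=\ell^2r$, where
\[
r(z,t)=th(z)-t^2\int_0^1(1-\theta)c_{yy}(z_{\theta t})\,d\theta .
\]
For smooth $v$, we use $(\pa_yv)(z_t)=\ell^{-1}\pa_t(v(z_t))$ and integrate by parts in $t$. This gives
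\begin{align}
\pa_yK[a]v&=K\big[\pa_ya-\ell^{-1}\pa_t\big((1+t\pa_y\ell)a\big)\big]v,\label{Ky}\\
XK[a]v&=K[a]Xv+K\big[Xa-\ell\,\pa_t(ar)\big]v .\label{KX}
\end{align}

Fix $\rho\in C_c^\infty(-\delta,\delta)$ with integral $1$, and set $J_n=K[\rho]$. These operators are uniformly bounded on $L^2$ and on $H^1$, and $J_n\to I$ strongly on $L^2$. By \eqref{KX},
\begin{equation}\label{LJ}
LJ_nv=J_nLv+K[\ell a]v,\qquad a=i\pa_t(\rho r)-t\rho\int_0^1b_y(z_{\theta t})\,d\theta .
\end{equation}
By \eqref{scale}, the functions $a$, $\pa_ta$, $Xa$ and $\ell\pa_ya$ are uniformly bounded. Applying \eqref{Ky} and \eqref{KX} to $\ell a$, we obtain
\begin{equation}\label{gain}
\|K[\ell a]v\|_{H^1}\leq C(\|v\|+\|Lv\|).
\end{equation}
By Lemma \ref{lemFr}, \eqref{LJ} and \eqref{gain} extend to all $v\in L^2$ with $Lv\in L^2$. Hence $v_n=J_nv$ is bounded in $\cE$ when $v\in\cE$. Finally, $\pa_yv_n\in L^2$ by \eqref{Ky} and $Xv_n\in L^2$, so $v_n\in H^1$.
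\end{proof}

Assume $(iii)$ and let $u\in\Dmax$. For each component $T$, apply Proposition \ref{propmoll} to $v=F'u$. The functions $Fv_n\in H^1(M)$ are bounded in $\Dmax$ and converge to $FF'u$ in $L^2$. By Corollary \ref{corFr}, $FF'u\in\Dmin$. Summing over $T$ and using Lemma \ref{lemloc}, we get $u\in\Dmin$. \qed

\subsection{Proof of Theorem \ref{thmsurf}, $(ii)\Rightarrow(iii)$}

Suppose that $T$ is not regular. We show that both deficiency indices are infinite. Take $\Phi$ from Lemma \ref{lemfol} $(ii)$; its Jacobian is $w=\pa\phi_x/\pa y_0$. Let $\psi$ be smooth and real, equal to $0$ for $x\leq\frac12$ and to $1$ for $x\geq1$. For $a\in C_c^\infty(I)$ and $\mu\geq1$, define $v_\mu\in L^\infty(T)$ by
\[
v_\mu(\Phi(x,y_0))=\psi(x)a(y_0)\exp\Big(i\mu y_0-i\int_0^xb(\Phi(x',y_0))\,dx'\Big),
\]
and $v_\mu=0$ outside the image of $\Phi$. Replacing $\psi$ by $-i\psi'$ and by $\psi-\psi(\cdot-S)$, we define smooth functions $f_\mu$ and $v_{\mu,S}$ respectively.

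The area of $\Phi(\{x>S\})$ tends to zero as $S\to\infty$. Hence $v_{\mu,S}\to v_\mu$ and $Lv_{\mu,S}\to f_\mu$ in $L^2$, uniformly in $\mu$. In particular, $Lv_\mu=f_\mu$ and $v_\mu\in\cE$.

The functions $f_\mu$ and $v_{\mu,S}$ oscillate with the phase $\mu y_0$, and $dy_0\in\cN$. So $(I-\Pi)f_\mu$ and $(I-\Pi)v_{\mu,S}$ tend to zero in $C^\infty$ as $\mu\to\infty$, and consequently $\|(I-\Pi)v_\mu\|\to0$. Moreover, $D_Y^*f_\mu=\mu w^{-1}f_\mu+O_{L^2}(1)$. Using \eqref{comm}, we find
\[
(\Pi v_\mu,D_Y^*L\Pi v_\mu)=(v_\mu,D_Y^*f_\mu)+o(\mu)=-i\mu\iint\psi\psi'|a|^2\,dx\,dy_0+o(\mu).
\]
By \eqref{flux2},
\[
\bb(Fv_\mu)=-\frac s2\,\mu\,\|a\|_{L^2(I)}^2+o(\mu).
\]
This is uniform for $a$ in the unit sphere of a finite-dimensional subspace of $C_c^\infty(I)$. So $-s\bb$ is positive definite on subspaces of arbitrarily large dimension. Choosing the other orientation in Lemma \ref{lemfol} $(ii)$ changes the sign of $s$. This completes the proof of Theorem \ref{thmsurf}. \qed

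\subsection{Proof of Proposition \ref{propsharp}}

Let $\Lambda=(1-\Delta)^{1/2}$ on $\T^2$.

$(i)$ Put $f=\sin x\sin y$ and
\[
X=\sin x\cos y\,\pa_x-\cos x\sin y\,\pa_y,\qquad P=\Lambda^{1/2}D_X\Lambda^{1/2}.
\]
The field $X$ is divergence free, its zeros are nondegenerate, and $Xf=0$. So $P$ is symmetric and of real principal type. On the invariant set $x=y=\xi=0$, we have $\dot\eta=\eta^2$ for $\eta\geq1$. Hence $H_p$ is incomplete.

Let $u\in\Dmax$. Then $v=\Lambda^{1/2}u\in H^{-1/2}$, $g=D_Xv\in H^{1/2}$ and $\bb(u)=\Im(v,g)$. We cut away the critical levels of $f$. On $\T^2\times[0,1]_r$, put
\[
d_1^2=\sin^2x+r^2,\qquad d_2^2=\sin^2y+r^2,\qquad d_3^2=1-f^2+r^2\geq\cos^2x+r^2 .
\]
Let $\chi_\e=\psi\big(\e\sum_j\log(4/d_j)\big)$, where $\psi\in C_c^\infty(\R)$ is real and $\psi(0)=1$. The $d_j$ are Lipschitz, so uniformly in $\e$,
\[
|\nabla\chi_\e|\leq C\sum_j\big(d_j\log(4/d_j)\big)^{-1}.
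\]
The planar Hardy inequality bounds the $L^2$ norm of $U/(|z|\log(4/|z|))$ on a small disc or half-disc by $C\|U\|_{H^1}$. Applying it in the variables $(x,r)$ and $(y,r)$, we see that the $\chi_\e$ are uniformly bounded multipliers of $H^1(\T^2\times(0,1))$. Their traces on $r=0$, again denoted by $\chi_\e$, are therefore uniformly bounded multipliers of $H^{1/2}(\T^2)$.

On $r=0$ we have $d_1d_2d_3=|f|(1-f^2)^{1/2}$. So $\chi_\e$ is a smooth function of $f$, vanishes near $f\in\{0,\pm1\}$, and tends to $1$ almost everywhere. Hence $\chi_\e^2g\to g$ weakly in $H^{1/2}$, and
\[
(v,g)=\lim_{\e\to0}(\chi_\e v,D_X\chi_\e v).
\]
Each component of $\{0<|f|<1\}$ has action-angle coordinates $(J,\theta)$, in which $X=\omega(J)\pa_\theta$ with $\omega\neq0$. As $\pa_\theta(\chi_\e v)\in H^{1/2}$, we have $\chi_\e v=v_0(J)+v_1$ with $v_1\in H^{1/2}$. Now $(v_0,D_Xv_1)=0$ and $(v_1,D_Xv_1)$ is real. Thus $\bb(u)=0$.

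$(ii)$ Take $P=D_x\Lambda^{m-1}$ and $V=\Lambda^{r/2}(\sin y)\Lambda^{r/2}$. The symbol $p$ does not depend on $(x,y)$, so $H_p$ is complete. On $\Sigma$ we have $H_p=|\eta|^{m-1}\pa_x$, so there are no radial points. On functions of $y$ alone, $P+V$ acts as a non-elliptic real principal type operator of order $r>1$ on $\T$. By Theorem \ref{thmcircle}, it has an $L^2$ eigenfunction with eigenvalue $i$. \qed

\section{Counterexamples in higher dimensions}\label{seccounter}

We use the following facts from Weyl's theory \cite[Appendix to \S X.1]{RS}. For a real continuous $U$, the operator $D_t^2+U(t)$ is essentially self-adjoint on $C_c^\infty(\R)$ if and only if both ends are in the limit point case. An end is in the limit circle case if and only if all solutions of $u''=Uu$ are square integrable near it. The classification is unchanged by bounded perturbations of $U$, and an end near which $U$ is bounded below is in the limit point case.

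\subsection{Wave operators on torus bundles}

Let $d\geq2$, and take a matrix in $SL_d(\Z)$ with positive eigenvalues whose characteristic polynomial is irreducible over $\mathbb Q$. After a linear change of variables, it is a matrix $B=\mathrm{diag}(\lambda_1,\dots,\lambda_d)$ preserving a lattice $\Gamma\subset\R^d$. Let $\Gamma^*=\{k\mid k\cdot\Gamma\subset2\pi\Z\}$. Then
\begin{equation}\label{nonzero}
k_1k_2\cdots k_d\neq0\quad\text{for all }k\in\Gamma^*\setminus\{0\},
\end{equation}
since otherwise the orbit of $k$ would span a proper rational invariant subspace.

Let $M$ be the quotient of $\R\times(\R^d/\Gamma)$ by $(t,x)\mapsto(t+1,Bx)$. Let $Q_t$ be a smooth family of quadratic forms on $\R^d$ of signature $(d-1,1)$ and constant determinant, with $Q_{t+1}(\xi)=Q_t(B\xi)$. Then $p=\tau^2+Q_t(\xi)$ is dual to a Lorentzian metric $g$ on the closed manifold $M$, and $-\Box_g=D_t^2+Q_t(D_x)$. Along a lifted trajectory of $H_p$, the momentum $\xi$ is constant and $\dot t=2\tau$. The trajectory is complete unless $|t|$ tends to infinity in finite time.

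The following decomposition is familiar from Riemannian Sol manifolds \cite{BDV}.

\begin{lem}\label{lemFourier}
$\Box_g$ is essentially self-adjoint if and only if $D_t^2+Q_t(k)$ is in the limit point case at $\pm\infty$ for every $k\in\Gamma^*\setminus\{0\}$.
\end{lem}

\begin{proof}
Functions on $M$ are the series $u=\sum_ku_k(t)e^{ik\cdot x}$ with $u_{Bk}(t)=u_k(t+1)$. The powers of $B$ act freely on $\Gamma^*\setminus\{0\}$. Up to a constant factor,
\[
\|u\|^2=\|u_0\|^2_{L^2(\R/\Z)}+\sum_k\|u_k\|^2_{L^2(\R)},
\]
where $k$ runs over representatives of the nonzero orbits. The equation $(-\Box_g\pm i)u=0$ is equivalent to $(D_t^2+Q_t(k)\pm i)u_k=0$ for all $k$. For $k=0$ this forces $u_0=0$, and the claim follows.
\end{proof}

For $d=2$, we take $B=\mathrm{diag}(\lambda,\lambda^{-1})$, where $\lambda>1$ and $\lambda+\lambda^{-1}\geq3$ is an integer. A \emph{profile} is a smooth function $w\geq0$ on $[0,1]$ which vanishes to infinite order at both endpoints. Given a profile, we put
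\begin{equation}\label{W}
W(n+t)=\lambda^{2n}w(t)\quad(n\in\Z,\ 0\leq t\leq1),\qquad Q_t(\xi)=2\xi_1\xi_2-W(t)\xi_1^2 .
\end{equation}
The corresponding metric is $g=dt^2+2dx_1dx_2+W(t)dx_2^2$.

\begin{lem}\label{lem3d}
$(i)$ If $\int_0^\infty(1+W)^{-1/2}dt=\infty$, then $g$ is geodesically complete. Otherwise it has an incomplete null geodesic.

\noindent$(ii)$ $\Box_g$ is essentially self-adjoint if and only if $D_t^2-k_1^2W$ is in the limit point case at $+\infty$ for every $k\in\Gamma^*\setminus\{0\}$.
\end{lem}

\begin{proof}
The function $W$ is bounded for $t\leq0$, so Lemma \ref{lemFourier} gives $(ii)$. Every trajectory satisfies $|\dot t|\leq C(1+W)^{1/2}$. The null trajectory with $\xi=(1,-\frac12)$ and $\tau>0$ satisfies $\dot t=2(1+W)^{1/2}$. This gives $(i)$.
\end{proof}

\subsection{A profile which reflects quantum particles}

A narrow deep well speeds up a classical particle, but it reflects a quantum particle as a strong point interaction does; compare \cite{KM}.

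\begin{prop}\label{propA}
For every $\lambda>1$, there is a profile such that $\int_0^\infty(1+W)^{-1/2}dt<\infty$ and $D_t^2-\alpha W$ is in the limit point case at $+\infty$ for every $\alpha>0$.
\end{prop}

\begin{proof}
Let $t_j$ be the midpoint of $I_j=[2^{-j},2^{1-j}]$ and let $\sigma_j=8^{-j}$. Take $0\leq\varphi\in C_c^\infty(-1,1)$ with integral $1$, and put
\[
w(t)=w_0(t)+\sum_{j\geq2}\lambda^{-2j^2}\varphi\Big(\frac{t-t_j}{\sigma_j}\Big),\qquad w_0(t)=\exp\big(-(t(1-t))^{-1/2}\big).
\]
This is a profile, and
\[
\int_0^\infty\frac{dt}{\sqrt{1+W}}\leq\int_0^1\sum_{n\geq0}\frac{dt}{\sqrt{1+\lambda^{2n}w_0}}\leq C\int_0^1(1+|\log w_0|)\,dt<\infty .
\]

Fix $\alpha>0$. Choose the integer $n_j=j^2+O(j)$ so that $\beta_j=\alpha\lambda^{2n_j-2j^2}\sigma_j$ satisfies
\[
\tfrac14\lambda^{-2}<\beta_j\sigma_j\leq\tfrac14 .
\]
For large $j$, we have $\alpha\lambda^{2n_j}w_0\leq1$ on $I_j$. Removing this term on the intervals $n_j+I_j$ is a bounded perturbation. So we may replace $\alpha W$ by a function $U$ which on $n_j+I_j$ consists only of a bump of integral $\beta_j$.

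Let $u$ solve $u''=-Uu$ with $\Im(\bar uu')=1$. Let $u_\pm,u'_\pm$ be its Cauchy data at $n_j+t_j\pm\sigma_j$. Consider the real solutions $\varphi_1,\varphi_2$ with data $(1,0)$ and $(0,1)$ at the left point. Since $2\beta_j\sigma_j\leq\frac12$, integrating the equation gives $\frac12\leq\varphi_1\leq1$ and $\frac12\leq\varphi_2'\leq1$ across the bump. At the right point we therefore have $|\varphi_1'|\geq\beta_j/2$, and $u_+'=\varphi_1'u_-+\varphi_2'u_-'$. Hence
\[
1\leq|u_-||u_-'|\leq\frac2{\beta_j}\big(|u_+'|+|u_-'|\big)^2,
\]
so that $\max|u_\pm'|^2\geq\beta_j/8$.

On each side of the bump, $u$ is affine on an interval of length at least $2^{-j-2}$. An affine function of slope $a$ on an interval of length $l$ has squared norm at least $|a|^2l^3/12$. Thus
\[
\int_{n_j+I_j}|u|^2\,dt\geq c\,\beta_j8^{-j}\geq c\lambda^{-2}/4
\]
for all large $j$, and $u$ is not square integrable near $+\infty$.
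\end{proof}

\subsection{A profile which transmits quantum particles}

\begin{prop}\label{propB}
For every sufficiently large $\lambda$, there is a profile such that $\int_0^\infty(1+W)^{-1/2}dt=\infty$ and $D_t^2-W$ is in the limit circle case at $+\infty$.
\end{prop}

Let $\HH$ be the upper half-plane with the hyperbolic distance $d$. Solutions of $u''=-Uu$ with $\Im(\bar uu')=1$ correspond, through $z=u'/u$, to $\HH$-valued solutions of
\begin{equation}\label{ric}
z'=-U-z^2,
\end{equation}
and $|u|^2=1/\Im z$. The flow of \eqref{ric} consists of real M\"obius maps, which are isometries of $\HH$. Pulling back a Lipschitz curve $\nu(t)\in\HH$ by this flow, we obtain the first of the inequalities
\begin{equation}\label{cmp}
\Big|\frac d{dt}d(z,\nu)\Big|\leq\frac{|\nu'+U+\nu^2|}{\Im\nu},\qquad\frac1{\Im z}\leq\frac{e^{d(z,\nu)}}{\Im\nu}.
\end{equation}
The second holds for any two points of $\HH$. Reversing the variable $t$ acts on solutions by the isometry $z\mapsto-\bar z$, which fixes $i\R_+$ pointwise.

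We first show that $z$ can be steered by a bounded perturbation in a time proportional to the distance. This is a resonance effect of the kind that goes back to von Neumann and Wigner \cite{NW}.

\begin{lem}\label{lemcontrol}
There are absolute constants $\e_0\in(0,1]$ and $C_k$ with the following property. Let $N\geq1$ be an integer, and let $z_0,z_1\in\HH$ satisfy $d(z_j,i)\leq\e_0N$. Then there is a real $f\in C_c^\infty(0,2N)$, depending continuously on $(z_0,z_1)$ in the supremum norm, such that:

\noindent$(i)$ $|f|\leq\frac12$ and $|f^{(k)}|\leq C_k$ for all $k$;

\noindent$(ii)$ the solution of \eqref{ric} with $U=1+f$ and $z(0)=z_0$ satisfies $z(2N)=z_1$, and $d(z,i)\leq\e_0N+1$ on $[0,2N]$.
\end{lem}

\begin{proof}
For $\zeta\in\HH$, let $\rho_\zeta=(\Im z)^{-1/2}$, where $z$ solves \eqref{ric} with $U=1$ and $z(0)=\zeta$. Fix a smooth $\psi:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$. Put
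\[
\rho=\psi\rho_\zeta+1-\psi,\qquad f_\zeta=\rho^{-4}-\rho''/\rho-1 .
\]
Then $f_\zeta\in C_c^\infty(0,1)$ depends smoothly on $\zeta$, and $f_i=0$. The function $\rho'/\rho+i\rho^{-2}$ solves \eqref{ric} with $U=1+f_\zeta$ and goes from $\zeta$ to $i$. Choose $\e_0$ so that $|f_\zeta|\leq\frac12$ when $d(\zeta,i)\leq\e_0$.

Let $r=d(z_0,i)$, and let $\zeta$ be the point of the geodesic segment from $i$ to $z_0$ at distance $r/N$ from $i$. The time-one flow for $1+f_\zeta$ is an isometry sending $\zeta$ to $i$. So it sends $z_0$ to a point at distance $r-r/N$ from $i$. After $N$ such steps, each of size $r/N$, we reach $i$. All choices are continuous in $z_0$. By \eqref{cmp}, $d(z,i)$ changes by at most $\frac12$ during a step. On $[N,2N]$ we use the same construction for $z_1$, reversed.
\end{proof}

The next lemma produces one half of the profile.

\begin{lem}\label{lemhalf}
Let $\lambda$ be sufficiently large, and then let $n_0$ be sufficiently large. Let $\mu_n\in[n,n+1]$ for $n\geq n_0$. There is a smooth $w\geq0$ on $[0,\frac12]$, vanishing to infinite order at $0$, with the following properties.

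\noindent$(i)$ $w=\omega_*^2$ near $\frac12$, where $\omega_*=n_0^4\lambda^{-n_0}$, and $w\leq2j^8\lambda^{-2j}$ on $[0,1/j]$ for $j\geq n_0$.

\noindent$(ii)$ For every $n\geq n_0$, the solution of \eqref{ric} with $U=\lambda^{2n}w$ and $z(0)=i\mu_n$ satisfies
\[
z(\tfrac12)=i\lambda^n\omega_*,\qquad\int_0^{1/2}\frac{dt}{\Im z}\leq Cn^{-3/2}.
\]
\end{lem}

\begin{proof}
We assume $\lambda>16$. In this proof, $C$ and $C_k$ denote absolute constants.

\emph{Step 1: a compact family of candidates.} For $j\geq n_0$ put
\[
N_j=\lceil5\e_0^{-1}\log j\rceil,\qquad a_j=\frac1j,\qquad b_j=a_j+\frac{2N_j}{j^4},\qquad J_j=\Big[a_j,a_j+\frac1{2j^2}\Big].
\]
For $n_0$ large, $b_j$ is an interior point of $J_j$. The gap $G_j$ between $J_j$ and $J_{j-1}$ has length comparable to $j^{-2}$. Choose a smooth nondecreasing $\omega>0$ on $(0,\frac12]$ such that
\[
\omega=j^4\lambda^{-j}\ \text{on }J_j,\qquad\omega=\omega_*\ \text{on }[a_{n_0},\tfrac12],\qquad|(\log\omega)^{(k)}|\leq C_kj^{2k}\log\lambda\ \text{on }G_j
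\]
for $k\ge1$. It suffices to interpolate $\log\omega$ in each gap by a rescaled fixed step function.

Let $B_j=\{z\in\HH\mid d(z,i)\leq\e_0N_j\}$, which is a closed Euclidean disc. The set $\mathcal K=\prod_{j\geq n_0}(B_j\times B_j)$ is convex, and compact in the product topology. For $\theta=(\theta_j)\in\mathcal K$, let $f_j$ be the function given by Lemma \ref{lemcontrol} for $N_j$ and the pair $\theta_j$. Put $w_\theta(0)=0$ and
\[
w_\theta(t)=\omega(t)^2\Big(1+\sum_{j\geq n_0}f_j\big(j^4(t-a_j)\big)\Big),\qquad 0<t\le\tfrac12 .
\]
On $J_j\cup G_j$, each derivative of $w_\theta$ is bounded by $\lambda^{-2j}$ times a polynomial in $j$. So $w_\theta$ is smooth and vanishes to infinite order at $0$. It satisfies $(i)$, and $\theta\mapsto w_\theta$ is continuous in the supremum norm.

Fix $n\geq n_0$ and $U=\lambda^{2n}w_\theta$. Let $z_n^-$ and $z_n^+$ solve \eqref{ric} with $z_n^-(0)=i\mu_n$ and $z_n^+(\frac12)=i\lambda^n\omega_*$. We look for $\theta$ such that $z_n^-=z_n^+$ for all $n$.

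\emph{Step 2: the interval $[0,a_n]$.} We apply \eqref{cmp} with $\nu=i\Omega$, where $\Omega=\max(\mu_n,\lambda^n\omega)$. Since $|U-\Omega^2|\leq\mu_n^2+|U-\lambda^{2n}\omega^2|$,
\[
\int_0^{a_n}\frac{|U-\Omega^2|}{\Omega}\,dt\leq\mu_na_n+\sum_{j>n}\lambda^{n-j}N_j\leq2+C\lambda^{-1}\log n .
\]
As $\Omega$ is nondecreasing, for $\lambda$ large we get
\[
d(z_n^-,i\Omega)\leq\log(\Omega/\mu_n)+2+\tfrac12\log n\quad\text{on }[0,a_n].
\]
We have $\Omega(a_n)=n^4$. Hence
\begin{equation}\label{inner}
d\big(n^{-4}z_n^-(a_n),i\big)\leq5\log n,\qquad\frac1{\Im z_n^-}\leq Cn^{-1/2}\quad\text{on }[0,a_n].
\end{equation}

\emph{Step 3: the interval $[b_n,\frac12]$.} We apply \eqref{cmp} with the WKB approximation $\nu=i\sqrt U-U'/(4U)$. It satisfies $\nu(\frac12)=z_n^+(\frac12)$, $\nu(b_n)=in^4$ and
\[
\nu'+U+\nu^2=-\tfrac14(\log U)''+\tfrac1{16}\big((\log U)'\big)^2 .
\]
This is $O(j^8)$ on $[a_j,b_j]$, is $O(j^4\log^2\lambda)$ on $G_j$, and vanishes elsewhere. On $J_j\cup G_j$ we have $\Im\nu\geq\frac12j^4\lambda^{n-j}$. So on $[b_n,\frac12]$,
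\[
d(z_n^+,\nu)\leq C\sum_{n_0\leq j<n}\lambda^{j-n}N_j+C\log^2\lambda\sum_{j>n_0}j^{-2}\leq\tfrac12\log n+1,
\]
if first $\lambda$ and then $n_0$ are large. Since $\Im\nu\geq n^4/2$ on this interval,
\begin{equation}\label{outer}
d\big(n^{-4}z_n^+(b_n),i\big)\leq5\log n,\qquad\frac1{\Im z_n^+}\leq Cn^{-7/2}\quad\text{on }[b_n,\tfrac12].
\end{equation}

\emph{Step 4: the fixed point.} By \eqref{inner} and \eqref{outer}, the continuous map
\[
\theta\longmapsto\big(n^{-4}z_n^-(a_n),\,n^{-4}z_n^+(b_n)\big)_{n\geq n_0}
\]
sends $\mathcal K$ into itself. By the Schauder--Tychonoff theorem it has a fixed point $\theta$. We take $w=w_\theta$.

On $[a_n,b_n]$ and in the variable $n^4(t-a_n)$, the function $n^{-4}z_n^-$ solves \eqref{ric} with the potential $1+f_n$. It starts at the first entry of $\theta_n$, so by Lemma \ref{lemcontrol} it ends at the second. Therefore $z_n^-=z_n^+$. The same lemma gives $1/\Im z_n^-\leq n^{-4}e^{\e_0N_n+1}\leq Cn$ on $[a_n,b_n]$. Together with \eqref{inner} and \eqref{outer}, this yields
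\[
\int_0^{1/2}\frac{dt}{\Im z_n^-}\leq C\big(n^{-3/2}+n^{-3}\log n+n^{-7/2}\big)\leq Cn^{-3/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Let $w^{(0)}$ and $w^{(1)}$ be given by Lemma \ref{lemhalf} for $\mu_n=n$ and $\mu_n=n+1$ respectively, with the same $n_0$. Define a profile by $w(t)=w^{(0)}(t)$ for $t\leq\frac12$ and $w(t)=w^{(1)}(1-t)$ for $t\geq\frac12$.

By Lemma \ref{lemhalf} $(i)$ with $j=2n$, the function $W$ is uniformly bounded on the intervals $[n,n+\frac1{2n}]$, $n\geq n_0$. Their total length is infinite, so $\int_0^\infty(1+W)^{-1/2}dt=\infty$.

By Lemma \ref{lemhalf} $(ii)$ and reversal of $t$, the flow of \eqref{ric} with $U=W$ carries the point $in$ at $t=n$ to $i\lambda^n\omega_*$ at $t=n+\frac12$, and then to $i(n+1)$ at $t=n+1$. These pieces join to one solution on $[n_0,\infty)$. The corresponding solution $u$ of $u''=-Wu$ satisfies $\int_n^{n+1}|u|^2dt\leq Cn^{-3/2}$. So $u$ and $\bar u$ are independent solutions which are square integrable near $+\infty$.
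\end{proof}

\subsection{Proof of Theorem \ref{thmcounter}}

Let $n=3$ and fix a large $\lambda$ with $\lambda+\lambda^{-1}\in\Z$. Part $(i)$ follows from Lemma \ref{lem3d}, Proposition \ref{propA} and \eqref{nonzero}. For $(ii)$, fix $k\in\Gamma^*\setminus\{0\}$ and divide the profile of Proposition \ref{propB} by $k_1^2$. The integral in Lemma \ref{lem3d} $(i)$ still diverges, and the operator in Lemma \ref{lem3d} $(ii)$ for this $k$ is in the limit circle case.

For the analytic example, take $d=3$. Let $\lambda_1>\lambda_2>1>\lambda_3>0$ be the roots of the irreducible polynomial $x^3-5x^2+6x-1$, and put
\[
Q_t(\xi)=\lambda_1^{2t}\xi_1^2-\lambda_2^{2t}\xi_2^2+\lambda_3^{2t}\xi_3^2 .
\]
The maps $(t,x)\mapsto(t+\sigma,B^\sigma x+x_0)$ are isometries of the universal cover, so $g$ is locally homogeneous. By \eqref{nonzero}, $Q_t(k)\to+\infty$ as $t\to\pm\infty$ for every $k\in\Gamma^*\setminus\{0\}$. Hence $\Box_g$ is essentially self-adjoint by Lemma \ref{lemFourier}. On the other hand, the null trajectory with $\xi=(0,1,0)$ and $\tau>0$ satisfies $\dot t=2\lambda_2^t$, and is incomplete.

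Finally, take products with flat tori. This preserves both geodesic completeness and the existence of an incomplete null geodesic. On each Fourier mode of the new factor, the wave operator changes by a real constant, so essential self-adjointness and its failure are preserved too. This gives all higher dimensions. Using $\pm g$ and flat factors of arbitrary signature gives all indefinite signatures. \qed

\begin{rem}\label{remnull}
The equivalence $(i)\Leftrightarrow(i')$ of Theorem \ref{thmsurf} also fails in dimension three. Take $d=2$ and
\[
Q_t(\xi)=-\lambda^{2t}\sin^2(2\pi t)\,\xi_1^2+2\cos(2\pi t)\,\xi_1\xi_2+\lambda^{-2t}\xi_2^2 .
\]
Consider a null trajectory. If $\xi_2\neq0$, then $Q_t(\xi)>0$ for all $t\in\Z$ or for all $t\in\Z+\frac12$, so $t$ stays bounded. If $\xi_2=0$, then $|\dot t|\leq C\lambda^t|\sin2\pi t|$, and again $t$ stays bounded. So $g$ is null complete. However, the trajectory with $p=1$, $\xi=(1,0)$ and $\tau>0$ is incomplete, because $\int_0^\infty(1+\lambda^{2t}\sin^22\pi t)^{-1/2}dt<\infty$.
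\end{rem}

\begin{thebibliography}{BDV}

\bibitem[BDV]{BDV} A. V. Bolsinov, H. R. Dullin, A. P. Veselov, Spectra of Sol-manifolds: arithmetic and quantum monodromy, Comm. Math. Phys. 264 (2006), 583--611.

\bibitem[CR]{CR} Y. Carri\`ere, L. Rozoy, Compl\'etude des m\'etriques lorentziennes de $T^2$ et diff\'eomorphismes du cercle, Bol. Soc. Brasil. Mat. 25 (1994), 223--235.

\bibitem[CB]{CB} Y. Colin de Verdi\`ere, C. Le Bihan, On essential-selfadjointness of differential operators on closed manifolds, Ann. Fac. Sci. Toulouse Math. (6) 31 (2022), 1287--1302.

\bibitem[DZ]{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem[Ge]{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem[GS]{GS} V. Guillemin, D. Schaeffer, On a certain class of Fuchsian partial differential equations, Duke Math. J. 44 (1977), 157--199.

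\bibitem[He]{He} M. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer, 1985.

\bibitem[K]{K} W. Kami\'nski, Non-self-adjointness of the Klein--Gordon operator on a globally hyperbolic and geodesically complete manifold. An example, arXiv:1904.03691.

\bibitem[KK]{KK} F. Kassel, T. Kobayashi, Spectral analysis on standard locally homogeneous spaces, arXiv:1912.12601.

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem[KM]{KM} A. Kostenko, M. Malamud, 1-D Schr\"odinger operators with local point interactions on a discrete set, J. Differential Equations 249 (2010), 253--304.

\bibitem[MO]{MO} S. Mehdi, M. Olbrich, Harmonic analysis on compact standard quotients of non-Riemannian semisimple symmetric spaces, arXiv:2607.25528.

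\bibitem[Me]{Me} L. Mehidi, Maximal simply connected Lorentzian surfaces with a Killing field and their completeness, arXiv:2001.03149.

\bibitem[Mou]{Mo} P. Mounoud, Compl\'etude et flots nul-g\'eod\'esibles en g\'eom\'etrie lorentzienne, Bull. Soc. Math. France 132 (2004), 463--475.

\bibitem[NW]{NW} J. von Neumann, E. Wigner, \"Uber merkw\"urdige diskrete Eigenwerte, Phys. Z. 30 (1929), 465--467.

\bibitem[RR]{RR} J. Rauch, M. Reed, Two examples illustrating the differences between classical and quantum mechanics, Comm. Math. Phys. 29 (1973), 105--111.

\bibitem[RS]{RS} M. Reed, B. Simon, \emph{Methods of modern mathematical physics II}, Academic Press, 1975.

\bibitem[Ta]{Ta} K. Taira, Equivalence of classical and quantum completeness for real principal type operators on the circle, arXiv:2004.07547.

\end{thebibliography}

\end{document}
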